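\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\gA}{\mathfrak A}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gN}{\mathfrak N}
\newcommand{\gF}{\mathfrak F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\sa}{\mathsf a}
\newcommand{\sg}{\mathsf g}
\newcommand{\st}{\mathsf t}
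\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\title[Local equilibrium and drift-diffusion]{Local equilibrium and drift-diffusion\\ for interacting quantum Brownian particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Does a quantum gas in contact with a thermal medium follow the local equilibria of the entropy minimization principle, and does its density obey a drift-diffusion equation? We prove that it does, starting from unitary dynamics. The system consists of $N$ particles in any dimension, with a repulsive pair potential, each coupled to an Ohmic heat bath of Caldeira--Leggett type. Planck's constant, the temperature, the friction and the interaction are fixed. Under diffusive scaling, the density converges to the solution of a nonlinear drift-diffusion equation with the exact quantum pressure, as long as this solution is smooth and stays in the gas phase. No Markov approximation, added noise or ergodic hypothesis is used.
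\end{abstract}

\maketitle

\section{Introduction}

We study the dynamical question that lies behind the quantum fluid models of Degond, M\'ehats and Ringhofer \cite{DR,DMR}. Suppose that a large quantum system evolves in contact with a thermal medium. Does its state minimize the free energy among the states with the same local density $n(x)$, and does $n$ then satisfy a closed equation?

In \cite{DMR} the first property is postulated. It leads to the quantum drift-diffusion equation, in which the current is $-n\nabla(\delta F/\delta n+V)$ and $F(n)$ is the constrained minimum of the free energy. M\'ehats and Pinaud \cite{MP} made this minimization rigorous in dimension one and identified the minimizer, the quantum Maxwellian, as a Gibbs state with a local chemical potential. Later work treated higher dimensions \cite{DP}, the Liouville equation with a BGK operator \cite{MP2}, and the drift-diffusion equation itself \cite{Pin}. In this theory, relaxation to local equilibrium is written into the collision operator. It is not deduced from a Hamiltonian.

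For classical particles with random forces, local equilibrium can be proved. This was done for diffusions in \cite{GPV,Var,OV,Yau}, and for Hamiltonian dynamics with weak noise in \cite{OVY}. Much less is known for unitary quantum dynamics. Nachtergaele and Yau \cite{NY} derived the Euler equations under an ergodic hypothesis and cutoff assumptions. Diffusion has been derived for a single particle at weak coupling, in a random potential \cite{ESY} or in thermal reservoirs \cite{DFP,DF,DK}, and so has the Einstein relation \cite{DFS}. For the quantum Langevin equation, Maassen \cite{Maa} proved return to equilibrium for one weakly anharmonic oscillator. We know of no earlier unconditional derivation of a nonlinear diffusion equation from the unitary dynamics of an interacting gas at fixed density and fixed coupling.

This paper gives such a derivation for the standard Hamiltonian model of quantum friction \cite{FKM,CL,FLO}. Each particle is attached to its own semi-infinite string, and the particles interact through a pair potential. They obey Boltzmann statistics, as in \cite{DMR,MP}. Theorem \ref{main} states that a quantum Maxwellian remains a minimizer of the free energy at leading order, and that its density follows the drift-diffusion equation associated with the free energy of the interacting quantum gas.

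Let us comment on the method. The general scheme is Yau's relative entropy method \cite{Yau}. It needs a lower bound on the entropy production, usually supplied by a Dirichlet form, and our dynamics has none. However, the observables that commute with the radiation already emitted form a half-sided modular inclusion (compare \cite{BY} for free chiral fields). For such inclusions, Ceyhan and Faulkner \cite{CF} proved a formula conjectured by Wall \cite{Wall} in connection with the quantum null energy condition; see also \cite{HL}. We use it to turn the entropy production into an energy, which dominates a sum of one term for each string. This sum replaces the Dirichlet form, with the sharp constant, and no Lieb--Robinson bound is needed. To pass from there to thermodynamics we adapt four known ideas: the energy--entropy inequalities of \cite{AS}, asymptotic modular theory \cite{AH}, the approximately inner flip of \cite{Con}, and the centroid form of the virial \cite{HBB}.

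The paper is organized as follows. Section \ref{s2} describes the model and states the theorem. Section \ref{s3} contains a priori bounds and a lower bound for the free energy. Section \ref{s4} studies the entropy production, and Section \ref{s5} proves local equilibrium. We pass to the limit in Section \ref{s6}. Two technical lemmas are proved in the Appendix.

Three problems are left open: Fermi and Bose statistics, profiles that cross a phase transition, and the nonlocal corrections of \cite{DMR}. These corrections concern variations of $n$ on the thermal wavelength, and they are invisible at the scale considered here.

\section{Notations and main result}\label{s2}

We choose units in which $\hbar$, the temperature and the friction coefficient equal $1$. We fix $d\ge1$, a mass $m>0$ and a cutoff frequency $\kappa>0$. The pair potential $w\in C_c^\infty(\RR^d)$ is even, nonnegative, supported in the unit ball, and $w(0)>0$. The external potential is $V(x)=|x|^2/2+V_b(x)$ with $V_b\in C_c^\infty$. The ratio of microscopic to macroscopic lengths is $\eps$.

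We write $S$ for Araki's relative entropy, with $S(\lambda\psi|\omega)=\lambda S(\psi|\omega)+\lambda\log\lambda$ for states $\psi,\omega$. We write $\omega^F$ for the unnormalized functional obtained by adding $F$ to the Hamiltonian of $\omega$, so that $S(\psi|\omega^F)=S(\psi|\omega)+\psi(F)$. See \cite{BR,OP} for these notions.

One particle, with position $q$, momentum $p$ and velocity $v=p/m$, is attached to a string $u(x)\in\RR^d$, $x>0$, with momentum density $\dot u$. In a trap of frequency $\nu>0$ centered at $a$, the Hamiltonian is
\[
H_{\nu,a}=\frac{|p|^2}{2m}+\frac{\nu^2}2|q-a|^2+\frac\kappa2|u(0)-q|^2+\frac12\int_0^\infty(|\dot u|^2+|u'|^2)\,dx .
\]
The fields $b=(\dot u+u')/2$ and $c=(\dot u-u')/2$ move at unit speed, toward the particle and away from it. We call them the in-field and the out-field, and write $b(h)=\int hb$, and so on. Let $\omega_{\nu,a}$ be the quasi-free KMS state of $H_{\nu,a}$, and $\gA$ the von Neumann algebra of $\omega_{\eps,0}$. It is generated by the Weyl operators $e^{i\Phi}$, where $\Phi$ is a real linear combination of components of $q$, $p$, $u(h)$ and $\dot u(h)$, with $h\in C_c^\infty(0,\infty)$. (These test functions are dense in $H^{1/2}(0,\infty)$.) We call such $\Phi$ {\em elementary}. A {\em linear observable} is a limit of elementary ones in variance.

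For $N$ particles we set $\gM=\gA^{\otimes N}$ and $\omega^0=\omega_{\eps,0}^{\otimes N}$, and we let $\alpha^0_t$ be the free dynamics. The interaction
\[
W=\sum_{i<j}w(q_i-q_j)+\sum_iV_b(\eps q_i)
\]
is bounded. It defines the dynamics $\alpha_t$ and its KMS state $\omega$, which is $(\omega^0)^W$ normalized. Put $F_{ij}=-\nabla w(q_i-q_j)$ and $F_i=\sum_{j\neq i}F_{ij}-\eps\nabla V(\eps q_i)$. The Heisenberg equations are the quantum Langevin equations with Drude cutoff:
\[
m\ddot q_i=F_i+f_i,\qquad \kappa^{-1}\dot f_i+f_i=-\dot q_i+2b_i(0),\qquad f_i=\kappa(u_i(0)-q_i).
\]
Let $\gN_r$ be the algebra of the particles and of the strings on $(0,r)$. By finite speed of propagation, $\alpha_t(\gN_r)\subset\gN_{r+|t|}$. For $h\in C_c^\infty(\RR)$, the operator $c_i[h]=\alpha_t(c_i(h(t-\cdot)))$ is independent of $t>\sup\supp h$. It describes the radiation emitted at the times in $\supp h$. Let $\gM_t\subset\gM$ be the algebra of operators that commute with all $e^{ic_i[h]}$, $\supp h\subset(-\infty,t)$.

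We next define the thermodynamic functions. Let $\xi(s)$, $s\in\RR/\mathbb Z$, be the centered Gaussian loop in $\RR^d$ with $\int\xi=0$ whose Fourier modes $k\in2\pi\mathbb Z\setminus\{0\}$ have variance $(mk^2+\kappa|k|/(\kappa+|k|))^{-1}$. For a bounded set $\Lambda$, put
\[
Z_n(\Lambda)=\frac1{n!}\int dx\ \EE\Big[\prod_i\mathbf 1_{x_i+\xi_i\subset\Lambda}\ e^{-\sum_{i<j}\int_0^1w(x_i+\xi_i-x_j-\xi_j)\,ds}\Big].
\]
The usual subadditivity argument \cite[Ch.~3]{Rue} applies to these loops. Along dilates of a parallelepiped, $-|\Lambda|^{-1}\log Z_n(\Lambda)$ converges to $f(\rho)$, uniformly for bounded $\rho=n/|\Lambda|$. The function $f$ is convex and continuous, and its Legendre transform $P(\mu)$ is the grand-canonical pressure. We put $\cP(\rho)=P(\mu)$ with $\mu\in\partial f(\rho)$ (say the smallest), and $\cP(0)=0$. We fix $\mu_*\le\infty$ such that $P$ is smooth with $P''>0$ on $(-\infty,\mu_*)$. Such a $\mu_*$ exists, since $P=e^\mu+\cdots$ is analytic in $e^\mu$ for $e^\mu\|w\|_{L^1}<1/e$ \cite[Thm.~2.1]{PU}.

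We shall use three standard facts on quasi-free states \cite{KL,Don,DJP}.
\begin{enumerate}
\item[(F1)] The variance of a linear observable $\Phi$ in $\omega_{\nu,a}$ is at most its classical variance plus $1/12$ of the classical variance of $\dot\Phi$. This follows from $\frac k2\coth\frac k2\le1+\frac{k^2}{12}$.
\item[(F2)] Let $z_\nu=\int dx\,\EE\, e^{-\nu^2\int|x+\xi|^2/2}\sim(2\pi/\nu^2)^{d/2}$ as $\nu\to0$. For bounded continuous $F$,
\[
z_\nu^n\,(\omega_{\nu,a}^{\otimes n})^F(1)=\int dx\ \EE\exp\Big(-\int_0^1\Big(F+\sum_i\frac{\nu^2}2|q_i-a|^2\Big)ds\Big),\qquad q_i=x_i+\xi_i .
\]
Here $F$ may depend on the positions and on differences $u_i(g)-q_i$ with $\int g=1$. These differences are represented by loops that are jointly Gaussian with $\xi_i$ and independent of $x_i$.
\item[(F3)] For $\nu>\eps$ we have $z_\nu\omega_{\nu,a}=z_\eps\omega_{\eps,0}^h$, with $h=(\nu^2|q-a|^2-\eps^2|q|^2)/2$. In particular $\omega_{\nu,a}$ is faithful and normal on $\gA$, and
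$S(\psi|\omega_{\nu,a})-\log z_\nu\le S(\psi|\omega_{\eps,0})-\log z_\eps+\psi(h)$.
\end{enumerate}
The partition function of the system is $Z=z_\eps^N(\omega^0)^W(1)/N!$.

\begin{theorem}\label{main}
Let $U$ be bounded with all its derivatives on $[0,\tau_*]\times\RR^d$. Assume that $\nabla^2U\to0$ as $|x|\to\infty$, uniformly in $\tau$, that $\sup(U-V)<\mu_*$, and that $n=P'(U-V)$ solves
\begin{equation}\label{dd}
\partial_\tau n=\operatorname{div}(n\nabla U)=\operatorname{div}\big(\nabla\cP(n)+n\nabla V\big).
\end{equation}
Let $N=\lfloor\eps^{-d}\int n(0,x)dx\rfloor$. Let the initial state $\vp$ be the quantum Maxwellian, that is, $\omega^{-G}$ normalized, with $G=\sum_iU(0,\eps q_i)$. Then for every $\tau\in(0,\tau_*]$ and every bounded continuous $J$,
\begin{equation}\label{conv}
\lim_{\eps\to0}\ \vp\circ\alpha_{\tau/\eps^2}\Big(\Big|\eps^d\sum_iJ(\eps q_i)-\int J(x)n(\tau,x)\,dx\Big|\Big)=0 .
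\end{equation}
Moreover, let $\cD(t)$ be the relative entropy of $\vp$ with respect to $\omega$ on $\gM_t$. Then
\begin{equation}\label{free}
\lim_{\eps\to0}\ \eps^d\big(\cD(\tau/\eps^2)-\log Z\big)=\int\big(f(n(\tau,x))+V(x)n(\tau,x)\big)\,dx .
\end{equation}
\end{theorem}

The quantity $\cD(t)-\log Z$ is the free energy of the system once the emitted radiation is disregarded. By \eqref{free}, it equals the thermodynamic minimum for the density $n(\tau)$. This is the entropy minimization principle.

\begin{remark}
No smallness is assumed on $m$, $\kappa$ or $w$. The condition $U-V<\mu_*$ serves to keep the profile away from phase transitions. The pressure $\cP$ depends on $m$ and $\kappa$ through the loops, which is a quantum effect: the classical pressure depends on neither.
\end{remark}

\begin{remark}
In terms of $U$, equation \eqref{dd} reads
\begin{equation}\label{eqU}
\partial_\tau U=\cP'(n)\Delta U+|\nabla U|^2-\nabla V\cdot\nabla U .
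\end{equation}
If $\nabla U(0)\in C_c^\infty$, $U(0)$ is constant at infinity and $\max U(0)-\min V<\mu_*$, the maximum principle keeps this equation uniformly parabolic. Classical parabolic theory then provides a solution as in the theorem for every $\tau_*$.
\end{remark}

\noindent{\em Outline of the proof of Theorem \ref{main}.} The entropy $\cD$ is nonincreasing and of size $N$. On times of order $\eps^{-2}$, its rate of decrease per particle is therefore small. Proposition \ref{rad} converts this into a bound on the deviation of each out-field from the thermal state. By time reversal, the in-fields obey a similar bound. Together these two fields determine the motion of the particle, so the KMS condition holds approximately for one-particle observables (Proposition \ref{kms}). We then exchange the content of a large box with an auxiliary Gibbs system, and deduce that the virial is given by the thermodynamic pressure (Proposition \ref{vir}). The sharp entropy production bound of Lemma \ref{ito} and the static bound of Proposition \ref{stat} close a Gronwall inequality.

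\section{Basic properties of the model and the free energy}\label{s3}

Of the initial state, this section uses only its permutation invariance and the bound $S(\vp|\omega)\le CN$. We write $\vp_t=\vp\circ\alpha_t$, $\|X\|_t^2=\vp_t(X^*X)$ and $\av X=\operatorname{Re}\vp_t(X)$. A dot denotes the generator of $\alpha_t$.

Given $g\in C_c^\infty(1,\infty)$ with $g\geq0$ and $\int g=1$, put $\lambda(x)=\int_x^\infty g$. For each particle, define
\[
Q=u(g),\quad Y=Q-q,\quad \Pi=p+\dot u(\lambda),\quad\Gamma=\Pi-Y,\quad\sB=b(g),\quad\sC=c(g).
\]
The equations of motion give
\begin{equation}\label{mot}
\dot Q=\sB+\sC,\qquad\dot\Pi=F+\sB-\sC,\qquad\dot\Gamma=F-2\sC+v .
\end{equation}
We use two profiles. The first, $g^0$, is supported in $(R,2R)$, where $R\ge4$. It is a smooth approximation of $2\pi e^{-2\pi(2R-x)}$, bounded independently of $R$, such that
\begin{equation}\label{g0}
\frac1{2\pi}\int g^0(x)^2e^{2\pi(2R-x)}dx\le1+e^{-R}.
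\end{equation}
The corresponding observables carry a superscript $0$. By (F1), the variance of $\Gamma^0$ is at most $CR$ for all $\nu\le1$. The second profile is $g(x)=R_1^{-1}g_*(x/R_1)$, with $g_*$ fixed and supported in $(1,2)$. Its observables carry no superscript.

We also use a box size $\ell$, a dilation parameter $\delta$, a truncation level $M$ and a macroscopic radius $R_0$. With $R$ fixed, $o(1)$ denotes a quantity that vanishes, uniformly in time, in the successive limits
\[
N\to\infty,\quad\ell\to\infty,\quad\delta\to0,\quad M\to\infty,\quad R_1\to\infty,\quad R_0\to\infty .
\]
The notation $o_N(1)$ refers to the first limit alone. In Proposition \ref{stat} and Section \ref{s6}, the constants $C$ are independent of all these parameters and of $R$.

Let $\chi\geq 0$ be smooth, equal to $1$ on the centered cube of side $\ell-\sqrt\ell$, and supported in that of side $\ell+\sqrt\ell$. Put $\chi_a=\chi(\cdot-a)$. We require that $\sum_{a\in\ell\mathbb Z^d}\chi_a^2=1$, that $|\nabla\chi|^2\le C/\ell$, and that all partial sums have smooth square roots. The usual construction with $e^{-1/x}$ has these properties. From now on, $\sum_a$ is restricted to $|\eps a|\le R_0$ and averaged over the translates of the lattice, and $\fint$ is the mean over the ball $|\eps a|\le R_0$.

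Given the positions, assign each particle $i$ independently to the box $a$ with probability $\chi_a^2(q_i)$. Let $I_a$ be the set of particles assigned to $a$, and put $n_a=|I_a|$ and $\rho_a=n_a/\ell^d$. The symbol $\EE$ refers to these assignments and to the joint law of the commuting variables $(q_i,Y_i)$ in $\vp_t$.

\begin{lemma}\label{apri}
Uniformly in $N$ and $t$, we have $\|\Phi_1\|_t^2\le C\omega_{\eps,0}(\Phi^2)$ for every linear observable $\Phi$. The expected number of pairs at distance at most $r$ is bounded by $C_rN$.
\end{lemma}
\begin{proof}
By Jensen's inequality, $S(\vp_t|\omega^0)+\vp_t(W)\le S(\vp|\omega)+\omega^0(W)\le CN$. By superadditivity, the one-particle marginal has bounded relative entropy. The first claim then follows from the entropy inequality and Gaussian tails. For the second, $w(0)>0$ implies that the number of such pairs in any set of particles is at most $C_r$ times their pair energy plus their number.
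\end{proof}

\begin{lemma}\label{ims}
Let $\psi$ be a state of finite relative entropy. Let $\chi_c(q,Y)$ be finitely many real smooth functions with bounded derivatives and $\sum\chi_c^2=1$. Then
\[
\sum_cS(\chi_c\psi\chi_c|\omega)\le S(\psi|\omega)+C\sup\sum_c|\nabla\chi_c|^2 .
\]
The same holds for one particle with $\omega_{\eps,0}$ in place of $\omega$.
\end{lemma}
\begin{proof}
Let $X$ be the column isometry $(\chi_c)$ and $\theta_s=[D\omega:D\psi]_s$. The relative entropy is the mean of a spectral measure whose characteristic function is $\psi(\theta_{-s})$ and whose negative tail is exponentially small. For the pair $(X\psi X^*,\omega\otimes\operatorname{Tr})$, the corresponding characteristic function is $\psi(X^*\alpha_s(X)\theta_{-s})$.

The vector $(\alpha_s(X)^*X-1)\Psi$ is $O(s)$, where $\Psi$ represents $\psi$, and $\theta_{-s}\Psi\to\Psi$. Hence the derivatives at $s=0$ add up, and the new relative entropy is $S(\psi|\omega)-i\psi(X^*\dot X)$. The last term is half the expectation of the sum of the double commutators of the $\chi_c$ with the kinetic energy, so it is at most $C\sup\sum|\nabla\chi_c|^2$. We conclude by restricting to diagonal matrices.
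\end{proof}

Let $\vp_t^a$ be the functional $X\mapsto\sum_i\vp_t(\chi_a(q_i)X_i\chi_a(q_i))$ on $\gA$. Lemma \ref{ims} for the one-particle marginal, together with (F3) and $Nz_{1/\ell}/z_\eps\le C\ell^d$, gives
\begin{equation}\label{norm}
\fint S(\vp_t^a|\omega_{1/\ell,a})\le C_{\ell,R_0}.
\end{equation}
By the entropy inequality, this has two consequences, both uniform in $N$ and $t$. Write all observables in coordinates centered at $a$. A bounded sequence that tends strongly to $0$ in the representation of $\omega_{1/\ell,0}$ tends to $0$ in mean square for $\fint\vp_t^a$. Also, a linear observable has second moment at most $C_{\ell,R_0}$ times its variance in $\omega_{1/\ell,0}$.

\begin{lemma}\label{short}
Let $\Phi$ be a linear observable of particle $1$ such that $|[\alpha^0_r(\Phi),q_1]|\le a_0$ for $0\le r\le s$. Then $\|\alpha_s(e^{i\Phi})-\alpha_s^0(e^{i\Phi})\|_t\to0$ as $s\to0$, uniformly in $N$, $t$ and $\Phi$.
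\end{lemma}
\begin{proof}
Let $\zeta=\zeta_0(A^{-1}\sum_je^{-\sqrt{1+|q_j-q_1|^2}})$, where $\zeta_0$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$. Lemma \ref{apri} gives $\|1-\zeta\|_t^2\le C/A$. Each unit cube contains at most $CA$ particles whose cutoff is nonzero. By Cauchy--Schwarz and symmetry, it follows that $\|\dot\zeta\|_t\le C_A$. With $E_r=\alpha^0_{s-r}(e^{i\Phi})$, we have
\[
\alpha_s(e^{i\Phi}\zeta)-\alpha^0_s(e^{i\Phi})\zeta=\int_0^s\alpha_r\big(i[W,E_r]\zeta+E_r\dot\zeta\big)\,dr .
\]
Since $E_r$ translates $q_1$ by at most $a_0$, we have $\|[W,E_r]\zeta\|\le C_{A,a_0}$. The difference in the statement is thus at most $C_{A,a_0}s+CA^{-1/2}$. Let $s\to0$ and then $A\to\infty$.
\end{proof}

The variance of $\alpha_s^0(\Phi)-\Phi$ tends to $0$ with $s$, uniformly in $\eps$, for every elementary $\Phi$. For $\Phi=p$ this is because the classical variance of $\dot p$ is finite, so that the variance is $O(|s|)$. Lemmas \ref{apri} and \ref{short} therefore give
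\begin{equation}\label{cont}
\lim_{s\to0}\ \sup_{N,t}\|\alpha_s(e^{i\Phi})-e^{i\Phi}\|_t=0 .
\end{equation}

We now turn to the free energy. For a state $\psi$ on $\gM$, put
\[
\cH_\tau(\psi)=S(\psi|\omega)-\log Z-\psi\Big(\sum_iU(\tau,\eps q_i)\Big)+\eps^{-d}\int P(U(\tau)-V)\,dx .
\]
Call a box {\em dense} if $\rho_a>\rho_1$, where $\rho_1$ is a large constant fixed below. Declare particle $i$ {\em large} with a probability that depends on $Y_i$, equals $0$ for $|Y_i|\le M$ and equals $1$ for $|Y_i|\ge2M$. We take the square roots of this probability and of its complement to be smooth, with gradient $O(1/M)$. Let $\mathsf b_i(q,Y)^2$ be the probability that $i$ is assigned to a box and that either this box is dense or $i$ is large. Let $m_a$ be the number of pairs in $I_a$ at distance at most $1$. Define
\begin{align*}
\cE_\tau(t)={}&\sum_a\EE\big[\ell^d|\rho_a-n(\tau,\eps a)|^2\mathbf 1_{\rho_a\le\rho_1}+(n_a+m_a)\mathbf 1_{\rho_a>\rho_1}\big]\\
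&+\sum_i\big(\|\mathsf b_iv_i\|_t^2+R^{-1}\|\mathsf b_i\Gamma_i^0\|_t^2\big).
\end{align*}

\begin{proposition}\label{stat}
If $\psi$ agrees with $\vp_t$ on $\gN_{2R_1}$, then $\cE_\tau(t)\le C\cH_\tau(\psi)+o(N)$. Moreover, $\cH_0(\vp)\le o(N)$ for the Maxwellian $\vp$.
\end{proposition}
\begin{proof}
{\em Step 1: decomposition.} Fix a translate of the lattice. Each box gives two classes, the large particles and the others. One more class contains the unassigned particles. Apply Lemma \ref{ims} to the product partition of unity indexed by the assignments $\mathbf c$ of particles to classes. The error is $CN(\ell^{-1}+M^{-2})$.

Write $\chi_{\mathbf c}\psi\chi_{\mathbf c}=p_{\mathbf c}\psi_{\mathbf c}$ with $\psi_{\mathbf c}$ a state, and let $n_c$ be the size of the class $c$. The Shannon entropy of $(p_{\mathbf c})$ is at most $\EE\log(N!/\prod n_c!)$ plus the logarithm of the number of possible vectors $(n_c)$. This logarithm is $O(NR_0^d\ell^{-d}\log\ell)$. Hence
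\[
S(\psi|\omega)-\log Z\ge\sum_{\mathbf c}p_{\mathbf c}\Big(S(\psi_{\mathbf c}|\omega^0)-N\log z_\eps+\psi_{\mathbf c}(W)+\sum_c\log n_c!\Big)-o(N).
\]
We now use the superadditivity of $S(\cdot|\omega^0)$ and drop all interactions between different boxes.

\step{Step 2: the contribution of each class.} Put $\mu_a=(U-V)(\tau,\eps a)$, which is bounded above. For a one-particle state $\psi'$ localized in the box $a$, (F3) with $\nu=1/\ell$ and the entropy inequality give
\begin{equation}\label{one}
S(\psi'|\omega_{\eps,0})-\log z_\eps\ge\tfrac12|\eps a|^2-\log\ell^d-C+C^{-1}\psi'\big(|v|^2+|\Gamma^0|^2/R\big).
\end{equation}
In a dense box we apply \eqref{one} to all the particles and keep their pair energy. The contribution to $\cH_\tau$ is at least $n_a(\log\rho_a-C)$, plus the pair energy, plus the last terms of \eqref{one}. We fix $\rho_1$ so that $\log\rho_1\geq C+1$.

In a box that is not dense, we apply \eqref{one} to the $n^+$ large particles. They contribute at least $n^+(\log(n^+/\ell^d)-C)$, plus the last terms of \eqref{one}. By Lemma \ref{apri}, the expected total number of large particles is $O(NR_1/M^2)$. By convexity, the sum of the first terms is therefore at least $-o(N)$.

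For the $\rho\ell^d$ remaining particles of the box we use (F3), the Gibbs variational principle and Lemma \ref{thermo} with $\delta=0$. Together with the term $\ell^dP(\mu_a)$, they contribute at least
\[
\ell^d\big(f(\rho)-\mu_a\rho+P(\mu_a)\big)-o(\ell^d)\ge C^{-1}\ell^d|\rho-n(\tau,\eps a)|^2-o(\ell^d).
\]
Here we used $\rho\le\rho_1$, the convexity of $f$, and $f''=1/P''\ge C^{-1}$ up to a density strictly above $\sup n$. Replacing $\rho$ by $\rho_a$ costs $o(N)$ in total.

Finally, the $n_\infty$ unassigned particles contribute at least $n_\infty(\log(n_\infty/N)-C)$, and $\EE n_\infty\le CN/R_0^2$. Commuting $v_i$ and $\Gamma^0_i$ with $\chi_{\mathbf c}$ costs $o(N)$. This proves the first claim.

\step{Step 3: the initial state.} We have $\cH_0(\vp)=-\log(Z\omega^{-G}(1))+\eps^{-d}\int P(U(0)-V)$. In (F2), restrict the integral to configurations with about $\ell^dn(0,\eps a)$ loops inside the cube of side $\ell-1$ centered at $a$, for each box $a$. The $o(N)$ leftover loops are spread evenly over the boxes. The cubes do not interact, and $P(\mu)=\mu n-f(n)$ for $n=P'(\mu)$. Hence $\cH_0(\vp)\le o(N)$.
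\end{proof}

\section{Entropy production and outgoing radiation}\label{s4}

Let $\Omega$ be the standard vector of $\omega$ and $\Delta_\Omega=e^{-L}$ its modular operator, so that $\alpha_t=\Ad e^{itL}$. The algebras $\gM_t=\alpha_t(\gM_0)$ decrease with $t$, and $\gM_{-r}\supset\gN_r$. The vector $\Omega$ is cyclic for $\gM_0$. Indeed, if $\eta\perp\gM_0\Omega$ and $X\in\gM_0$, then $t\mapsto(\eta,\alpha_t(X)\Omega)$ extends analytically to a strip and vanishes for $t\geq0$, hence for all $t$.

Thus $\gM_0\subset\gM$ is a half-sided modular inclusion. By \cite{Wie,AZ}, there is a unitary group $\sT(a)=e^{ia\sP}$ fixing $\Omega$, with $\sP\ge0$, such that
\[
e^{itL}\sT(a)e^{-itL}=\sT(e^{2\pi t}a),\qquad\gM_t=\gM(e^{2\pi t}),\qquad\gM(a):=\sT(a)\gM\sT(-a).
\]
We use the following result.

\begin{theorem}[Lemma 1 and Corollary 1 of \cite{CF}]\label{ant}
Let $\Psi_0$ be a unit vector with $\|\sP^{1/2}\Psi_0\|<\infty$ and with finite relative entropy with respect to $\Omega$ on $\gM$ and on $\gM'$. Then its relative entropy $S(a)$ on $\gM(a)$ is Lipschitz in $a$. For almost every $a>0$ and every $E>-S'(a)/2\pi$, there is a unit vector $\Psi$ that induces the same state on $\gM(a)$ and satisfies $\|\sP^{1/2}\Psi\|^2\le E$. Its relative entropy on $\gM$ is at most $S(a)+2\pi aE$.
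\end{theorem}

To apply it, we first modify $\vp$ slightly.

\begin{lemma}\label{init}
For large $k$, let $\vp^k$ be the state of the normalized vector $e^{-(L-G)/2-(L-G)^2/k}\Omega$. This vector satisfies the assumptions of Theorem \ref{ant}. Moreover, $\vp^k\le(1+\eta_k)\vp$ with $\eta_k\to0$.
\end{lemma}
\begin{proof}
The vector $\Omega_G=e^{-(L-G)/2}\Omega$ represents $\vp$ up to normalization. Each $e^{is(L-G)}\Omega_G$ is obtained from it by a unitary of $\gM'$. So $e^{-(L-G)^2/k}\Omega_G$ is obtained from $\Omega_G$ by a contraction of $\gM'$, and it converges to $\Omega_G$. This gives the domination and the finite entropy on $\gM$.

The same vector equals $\int f(s)\Theta_s\Omega\,ds$, where $|f|$ is Gaussian and $\Theta_s=e^{is(L-G)}e^{-isL}\in\gM_{-|s|}$. Its state on $\gM'$ is therefore dominated by a multiple of that of $\Omega$.

It remains to bound the energy. Let $\eta=\Theta\Omega$ with $\Theta\in\gM(a)$ unitary, and let $\Delta_a$ be the modular operator of $\gM(a)$. We continue the identity $\Delta_\Omega^{is}\eta=\sT(a(e^{-2\pi s}-1))\Delta_a^{is}\eta$ analytically to $s=-i\theta$, $0<\theta<1/2$. This gives
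\[
\|e^{a\sin(2\pi\theta)\sP}\Delta_\Omega^\theta\eta\|=\|\Delta_a^\theta\eta\|\le1 .
\]
Letting $\theta\to0$ and using Fatou's lemma, we get $2\pi a\|\sP^{1/2}\eta\|^2\le(\eta,L\eta)$. Hence $\|\sP^{1/2}\Theta_s\Omega\|^2\le\|G\|e^{2\pi|s|}$, and the integral over $s$ converges.
\end{proof}

By domination and lower semicontinuity, $\cH_0(\vp^k)\to\cH_0(\vp)$, and $\cD(t)$ converges for each $N$ and $t$. It therefore suffices to prove Theorem \ref{main} for $\vp^k$ with $k$ arbitrarily large, depending on $N$. We write $\vp$ for this state from now on. The entropy production $\sigma=-\cD'$ satisfies $\sigma\ge0$ and $\int\sigma\le CN$.

We now describe the out-field in the coordinate $y=e^{2\pi t}$. Put $c_i\{h\}=c_i[h(e^{2\pi\cdot})]$ for $h\in C_c^\infty(0,\infty)$. Let $h^\sharp$ be the Hilbert transform of $h$, with the sign for which $c\{h\}+ic\{h^\sharp\}$ lowers the energy.

\begin{proposition}\label{rad}
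The fields $c_i\{h\}$ extend to a representation of the Weyl relations for $h\in H^{1/2}(\RR)$, covariant under $\sT$, in which $\Omega$ induces the vacuum state. They commute with $\gM(a)$ when $\supp h\subset(-\infty,a)$.

For almost every $t$ and every $\sigma'>\sigma(t)$, there is a unit vector $\Psi$ that represents $\vp$ on $\gM_t$ and has relative entropy at most $\cD(t)+\sigma'/2\pi$ on $\gM$. It can be chosen so that
\begin{equation}\label{ann}
\|(c_i\{h\}+ic_i\{h^\sharp\})\Psi\|^2\le e_i\int|h|^2dy,\qquad\sum_ie_i\le\frac{\sigma'}{4\pi^2e^{2\pi t}},
\end{equation}
with numbers $e_i\geq0$ that do not depend on $h$.
\end{proposition}
\begin{proof}
{\em Step 1: the equilibrium out-field is thermal.} The $c_i[h]$ have the commutators of independent chiral fields with energy $\int c^2$. In $\omega^0$, the equal-time out-fields are Gaussian with the thermal covariance
\begin{equation}\label{cov}
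\frac1{4\pi}\int\frac{k}{1-e^{-k}}|\hat h(k)|^2dk .
\end{equation}
Since $\omega$ is stationary, we may compute $\omega(e^{ic[h]})$ at a late time, when $c[h]$ is an equal-time out-field far from the particles. By the Riemann--Lebesgue lemma, these distant Weyl operators converge weakly to their expectation in $\omega^0$. So the $c_i[h]$ have covariance \eqref{cov} in $\omega$ too. In the variable $y$, this is the vacuum of the chiral current restricted to $y>0$.

\step{Step 2: $\sT$ translates the out-field.} The algebra $\gF$ of all the out-fields is $\alpha$-invariant. By Takesaki's theorem, there is an $\omega$-preserving conditional expectation onto it. It maps $\gM_0$ into the relative commutant in $\gF$ of the fields in $0<y<1$. By Haag duality and strong additivity of the chiral current \cite{BS}, this relative commutant is the algebra $\gF_0$ of the fields in $y>1$.

Hence the modular operators of $\gM$ and $\gM_0$ restrict on $\overline{\gF\Omega}$ to those of $\gF$ and $\gF_0$. By the Bisognano--Wichmann property, the latter generate the dilations about $y=0$ and $y=1$. So $\sT(a)$ acts on $\overline{\gF\Omega}$ as translation. Since $\Omega$ is separating for $\gM$, we get $\sT(a)c\{h\}\sT(-a)=c\{h(\cdot-a)\}$ for $a\ge0$.

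We use this relation to define $c\{h\}$ for all $h\in C_c^\infty(\RR)$. The commutation with $\gM(a)$ follows by translation. Split $h$ into parts supported in $y>0$ and in $y<1$. Their Weyl operators lie in $\gM$ and in $\gM(1)'$, and $\Omega$ is separating for both algebras. The representation is therefore strongly continuous for the $H^{1/2}$ norm.

\step{Step 3: the energy bound.} We follow the argument of \cite{BHS}. Take finitely many orthonormal modes, with annihilation operators $a_j$, whose momenta lie in compact subsets of $[k_j,\infty)$, $k_j>0$. By \cite{Heg}, there is a dense domain on which all products of fields are tempered distributions. The maximal such domain is invariant under $f(\sP)$ for $f\in C_c^\infty$, and on it $a_j$ lowers $\sP$ by at least $k_j$.

A vector of this domain with energy at most $E$ is thus annihilated by every monomial in the $a_j$ of total weight $\sum k_j>E$. Hence $\mathbf 1(\sum k_ja_j^*a_j>E)\le\mathbf 1(\sP>E)$. Integration in $E$ gives $\sum k_ja_j^*a_j\le\sP$.

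Take $\Psi$ from Theorem \ref{ant}, noting that $\sigma(t)=-2\pi aS'(a)$ at $a=e^{2\pi t}$. Let $e_i$ be the supremum of $\sum k_j\|a_j\Psi\|^2$ over such families of modes of the string $i$. Then $\sum e_i\le\|\sP^{1/2}\Psi\|^2$. The vacuum variance of $c\{h\}$ is $\frac1{4\pi}\int_0^\infty k|\hat h|^2dk$, and $c\{h\}+ic\{h^\sharp\}$ is twice its annihilation part. Splitting $\hat h$ into narrow bands and using Cauchy--Schwarz gives \eqref{ann}, because $\frac1\pi\int_0^\infty|\hat h|^2dk=\int|h|^2dy$.
\end{proof}

Time reversal exchanges $b$ and $c$, and Lemma \ref{init} is symmetric under it. So there is an analogous statement for the in-fields. It concerns the algebra that commutes with the radiation arriving after time $t$, and a rate $\sigma_-\geq0$ with $\int\sigma_-\le CN$.

Put $T=\log\log N$. Call a time $t$ {\em good} if Proposition \ref{rad} applies at $t-T$, its analogue applies at $t+T$, and $\sigma(t-T)+\sigma_-(t+T)\le\eps N$. The other times have measure $O(1/\eps)$.

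When we work at a time $t$, we shift it to $0$. The out-field at distance $x$ is then located at $y=e^{-2\pi x}$. At good times, \eqref{ann} holds with $e_i=o_N(1)$ for some $i$. Differentiating $(\Psi,e^{i\lambda c_i\{h\}}\Psi)$ in $\lambda$ and using the commutation relations, we find
\begin{equation}\label{vac}
(\Psi,e^{ic_i\{h\}}\Psi)-(\Omega,e^{ic_i\{h\}}\Omega)\to0,\qquad\|c_i\{h\}\Psi\|-\|c_i\{h\}\Omega\|\to0 .
\end{equation}
In particular, at good times the square of each fixed $b_1(h)$ or $c_1(h)$ is asymptotically uniformly integrable in $\vp_t$.

\begin{lemma}\label{ito}
(i) Let $X_i=\nabla U(\tau,\eps q_i)$. For almost every $t$, with $\sigma=\sigma(t-2R)$,
\[
\Big|\sum_i\av{X_i\cdot\sC_i^0}\Big|\le\Big((1+e^{-R})\,\sigma\sum_i\av{|X_i|^2}\Big)^{1/2}+C\eps\big(Ne^{-R}+\sqrt{N\sigma}\big).
\]
(ii) Let $t$ be good. Let $\sg_i(q)$ be smooth bounded functions that are exchanged by permutations. Let $h\in C_c^\infty$ be supported in $[r,\infty)$, with $r\geq4$ and $|h|\le1$. Let $\Phi$ be a local linear observable, and $\Phi^{\rm out}$ an out-field with the same commutators as $\Phi$ with the out-fields in $x>1$. Then
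\[
\av{\Phi_i\sg_ic_i(h)}=\av{\sg_i}\operatorname{Re}\omega(\Phi^{\rm out}c(h))+O\big(e^{-r}(\|\Phi\|_t+\omega((\Phi^{\rm out})^2)^{1/2})\big)+o_N(1).
\]
The same holds for the in-fields.
\end{lemma}
\begin{proof}
Regard $h$ as a function of $y$, supported in $0<y\le e^{-2\pi r}$. Decompose $h^\sharp=h_{\rm far}+\sum_{j\ge0}h_j$ smoothly. Here $h_{\rm far}$ is supported in $y<e^{-2\pi}$, and $h_j$ corresponds to emission times in $(j-2,j)$. As a function of time, $h_j$ is $O(e^{-2\pi(r+j)})$ with all its derivatives. For a symmetric operator $X$ built from the local observables,
\begin{equation}\label{split}
\begin{split}
\av{Xc(h)}={}&\operatorname{Re}\big(X\Psi,(c\{h\}+ic\{h^\sharp\})\Psi\big)-\tfrac i2\big(\Psi,[X,c\{h_{\rm far}\}]\Psi\big)\\
&-\sum_j\operatorname{Re}\big(X\Psi,ic\{h_j\}\Psi\big).
\end{split}
\end{equation}

For (i), take $h=g^0$, $r=R$, and the vector $\Psi$ associated with the time $t-2R$. By \eqref{ann} and \eqref{g0}, the first terms of \eqref{split} sum to at most the square root in the statement, with $\sigma'$ in place of $\sigma$. The commutator vanishes.

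Since $\alpha_j(X_i)$ commutes with $c_i\{h_j\}$, we may replace $X_i$ by $X_i-\alpha_j(X_i)$ in the $j$-th term of the series. This operator has norm $O(\eps j)$ on $\Psi$, by Lemma \ref{apri}. Moreover, \eqref{ann} gives
\[
\sum_i\|c_i\{h_j\}\Psi\|^2\le CNe^{-4\pi(R+j)}+C\sigma'e^{-2\pi j}.
\]
Summing over $j$ and letting $\sigma'\downarrow\sigma$ proves (i).

For (ii), by symmetry we may take the index $i$ of \eqref{vac}. Let $X$ be the symmetrized product of $\sg_i$ and $\Phi_i$. The first term of \eqref{split} is $o_N(1)$, and the series is $O(e^{-r}\|\Phi\|_t)+o_N(1)$. The commutator term is $\av{\sg_i}$ times a constant. We identify this constant by applying \eqref{split} with $\Psi=\Omega$ and $X=\Phi^{\rm out}$.
\end{proof}

\section{Local equilibrium}\label{s5}

Throughout this section we fix a sequence of good times and shift them to $0$. We restrict $\vp$ to $\gN=\gN_T$. Mixing it with $e^{-N}\omega$, which affects none of the estimates, we may assume that it is faithful. Let $\Psi$, $J$ and $\Delta=e^{-\sK}$ be its standard vector and modular data, and put $\beta_s=\Ad e^{is\sK}$. The vector provided by Proposition \ref{rad} is now called $\Psi^+$.

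Call a bounded sequence of local operators $A$ {\em thermal} if $\|(\beta_s(A)-\alpha_s(A))\Psi\|\to0$ for every $s$. This is an asymptotic form of the KMS condition.

\subsection{The KMS condition}

\begin{proposition}\label{kms}
For every elementary observable $\Phi$ of one particle, $e^{i\Phi}$ is thermal.
\end{proposition}
\begin{proof}
{\em Step 1: three rules.} Let $A$ be thermal and satisfy the continuity property \eqref{cont}. Then $A\Psi$ is uniformly approximated by $f(\sK)A\Psi$ with $f\in C_c^\infty$. We have
\begin{equation}\label{partner}
f(\sK)A\Psi=A'\Psi,\qquad A'=J\Big(\int f_1(r)\beta_r(A^*)\,dr\Big)J\in\gN',
\end{equation}
where $f_1\in L^1$ depends only on $f$. The same holds for $\beta_s(A)\Psi$. It follows that $A_1A$ is thermal whenever $A_1$ is. Second, $\alpha_r(A)$ is thermal, by the group law. Third, a sequence that is approximated by thermal ones in $\|\cdot\|_t$, uniformly in $N$ and $t$, is thermal.

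\step{Step 2: in-fields and out-fields.} Let $A=e^{ic_i(h)}$, with $i$ as in \eqref{vac}. Put $A(f)=\int_{|s|\le T/2}f(s)\alpha_s(A)\,ds$, where $\hat f(\lambda)=\int f(s)e^{i\lambda s}ds$ belongs to $C_c^\infty$. Let $f^\flat$ have Fourier transform $e^{-\lambda}\hat f$.

By the Bisognano--Wichmann property, there is an integral $A'$ of Weyl operators localized in $y<0$ such that $A(f^\flat)\Omega\approx A'\Omega$ and $A(f)^*\Omega\approx A'^*\Omega$. Here $\approx$ means that the difference tends to $0$. By \eqref{vac}, the same relations hold on $\Psi^+$. Since $A'$ commutes with $\gN$, we obtain, for all $X\in\gN$,
\[
|\vp(XA(f^\flat))-\vp(A(f)X)|\le o_N(1)\big(\|X\Psi\|+\|X^*\Psi\|\big).
\]
With $\eta=X^*\Psi$, the left-hand side is $|(\eta,A(f^\flat)\Psi)-(\Delta^{1/2}\eta,\Delta^{1/2}A(f)\Psi)|$. These vectors $\eta$ form a core for $\Delta^{1/2}$, so
\[
(1+\Delta)^{-1}A(f+f^\flat)\Psi\approx A(f)\Psi .
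\]
Asymptotically, $(1+\Delta)^{-1}$ thus multiplies $\hat f$ by $(1+e^{-\lambda})^{-1}$. By \eqref{vac}, $\|A(f)\Psi\|^2$ converges to $\int|\hat f|^2d\mu$ for a fixed finite measure $\mu$. Polynomial approximation then shows that $e^{is\sK}$ multiplies $\hat f$ by $e^{is\lambda}$. Letting $f$ tend to a Dirac mass, we conclude that $A$ is thermal. By symmetry this holds for every $i$, and by time reversal it holds for the in-fields.

\step{Step 3: the displacement of the string.} Let $Q$ correspond to the wide profile, with $R_1$ arbitrarily large, and put $A=e^{ik\cdot Q}$. On $\gN$, the operator $Q$ has the same commutators as $c(1-\lambda)-b(1-\lambda)$. Hence $\Ad A$ is the product of two automorphisms of $\gN$.

The first is implemented by $e^{ik\cdot c\{h\}}$, where $h(\pm e^{-2\pi x})=1-\lambda(x)$. This $h$ is a logarithmic cutoff, and the vacuum variance of $c\{h\}$ is $O(1/R_1)$. By \eqref{vac}, this automorphism changes $\vp$ on $\gN$ by $O(R_1^{-1/2})+o_N(1)$ in norm. The same holds for the second one, by time reversal.

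The Powers--St\o rmer inequality now gives
\[
\|(1-\Delta^{1/2})A\Psi\|=\|A\Psi-JA^*J\Psi\|\le CR_1^{-1/4}+o_N(1).
\]
So $\beta_s(A)\Psi$ is close to $A\Psi$. The same is true of $\alpha_s(A)\Psi$, because $\|\dot Q\|_t=O(R_1^{-1/2})$.

For a fixed profile $\tilde g$, the difference $u(\tilde g)-Q$ is the sum of an in-field and an out-field. So $e^{ik\cdot u(\tilde g)}=A_1A$ with $A_1$ thermal. Replace $\beta_s(A)\Psi$ and $\alpha_s(A)\Psi$ by $JA^*J\Psi$, commute this unitary with $\beta_s(A_1)$ and $\alpha_s(A_1)$, and let $R_1\to\infty$. This shows that $e^{ik\cdot u(\tilde g)}$ is thermal.

\step{Step 4: position and momentum.} Let $\bar q$ be a smooth average of $\alpha^0_r(q)$ over $0<r<s$. The boundary condition reads $q=u(0)-u'(0)/\kappa$. Together with d'Alembert's formula, it gives
\[
\bar q=u(\tilde g)+b(h_1)+\alpha^0_s(c(h_2)),\qquad h_1,h_2\in C_c^\infty(0,\infty),
\]
where $\|h_1\|_{L^1}$ is bounded as $s\to0$. For $0\le r\le s\le1$, the commutators of $\alpha_r^0(q)$ with $\bar q$, $u(\tilde g)$ and $b(h_1)$ are bounded. For the last one, this is because the response function of $q$ to the in-field is Lipschitz.

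So Lemma \ref{short} applies to $c(h_2)$. Up to a phase and an error that vanishes with $s$, the operator $e^{ik\cdot\bar q}$ equals $e^{ik\cdot u(\tilde g)}e^{ik\cdot b(h_1)}\alpha_s(e^{ik\cdot c(h_2)})$, which is thermal. Since $\bar q\to q$ in variance, $e^{ik\cdot q}$ is thermal.

Similarly, $m(\alpha_s^0(q)-q)/s\to p$ in variance. Lemma \ref{short} applies to $k\cdot q$ with $k=ma/s$, because $[\alpha^0_r(q),q]=O(r)$. So, up to a phase, $e^{ia\cdot p}$ is approximated by the thermal operators $e^{-ik\cdot q}\alpha_s(e^{ik\cdot q})$. Every elementary Weyl operator is a product of those treated above.
\end{proof}

We must extend this to operators that involve all the particles near a box. Put $\eta=(1-\chi^2)^{1/2}$. Let $\theta$ be the square of a smooth compactly supported function, equal to $1$ within distance $2$ of $\supp\chi$. With $\zeta_0$ as in Lemma \ref{short} and a parameter $M'$, put $\zeta=\zeta_0(\sum_j\theta(q_j-a)/M')$.

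\begin{lemma}\label{clos}
Fix $n$. For $k\le n$, let $O^k=\chi_a(q)e^{i\Phi^k}\chi_a(q)$, where $\Phi^k$ is elementary and written in coordinates centered at $a$. For $I=\{i_1<\dots<i_n\}$, put
\[
A_I=O^1_{i_1}\cdots O^n_{i_n}\,\zeta\prod_{j\notin I}\eta(q_j-a).
\]
Then $\fint\sum_I\|(\beta_s(A_I)-\alpha_s(A_I))\Psi\|^2\to0$ for every $s$.
\end{lemma}
\begin{proof}
All norms in this proof include the mean over $a$.

\step{Step 1: one particle.} Consider the operators $O=f(q-a)e^{i\Phi}$ with $f\in C_c^\infty$ and $\Phi$ elementary and translation invariant. They span a $*$-algebra that contains the $O^k$. Plancherel's formula in $a$ gives
\begin{equation}\label{pl}
\sum_j\|(\beta_s-\alpha_s)(O_j)\Psi\|^2\le C\int|\hat f(k)|^2\|(\beta_s-\alpha_s)(e^{ik\cdot q_1}e^{i\Phi_1})\Psi\|^2dk\to0 .
\end{equation}
In the same way, $\limsup_N\sum_j\|(\beta_s(O_j)-O_j)\Psi\|^2\to0$ as $s\to0$. So the family $(\beta_s(O_j)\Psi)_j$ is approximated in $\ell^2$ by $(O_j'\Psi)_j$, with $O_j'$ as in \eqref{partner}.

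Moreover, $\sum_jO_j'^*O_j'\le Z'$, where $Z'\in\gN'$ is an integral of conjugates, under $J$ and $\beta_r$, of a local particle number. By Lemma \ref{apri}, $\|Z'\Psi\|\le C$.

\step{Step 2: labels from the commutant.} Put $q_j'=Jq_jJ$, and let $\gamma$ denote $\beta_s$ or $\alpha_s$. We have $\|\alpha_r(e^{ik\cdot q_1})-e^{ik\cdot q_1}\|_t\le C|kr|$ for $|k|\le1$. By Proposition \ref{kms}, the spectral measure of $\sK$ in $e^{ik\cdot q_1}\Psi$ therefore concentrates at $0$ when $N\to\infty$ and then $k\to0$. Since $\Delta^{1/2}e^{ik\cdot q_1}\Psi=e^{ik\cdot q_1'}\Psi$ is a unit vector, it follows that $(e^{ik\cdot q_1'}\Psi,\gamma(e^{ik\cdot q_1})\Psi)\to1$ in this limit.

The operators $\gamma(q_1)$ and $q_1'$ commute, so the law of their difference is tight. Let $E_{\mathcal J}\in\gN'$ be the projection on the event that $\mathcal J=\{j:|q_j'-a|\le r\}$. Take $r$ large and then $m'$ large. Up to a small probability, $|\mathcal J|\le m'$, and every $j$ with $\gamma(q_j)\in a+\supp\theta$ belongs to $\mathcal J$.

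The columns $(A_I)_I$ are uniformly bounded, because of $\zeta$. On the range of $E_{\mathcal J}$, we may therefore omit the particles outside $\mathcal J$ from the $A_I$, at a small cost. By the Stone--Weierstrass theorem, what remains is approximated in norm by polynomials in operators $O_j$, $j\in\mathcal J$.

\step{Step 3: products.} Let $E_{kj}$ be the sum of the $E_{\mathcal J}$ for which $j$ is the $k$-th element of $\mathcal J$. Put $\gamma^{(k)}(O)=\sum_jE_{kj}\gamma(O_j)$, which has norm at most $\|O\|$. By Step 2, it suffices to show that a product of such operators gives asymptotically the same vector on $\Psi$ for $\gamma=\beta_s$ and for $\gamma=\alpha_s$.

Let $\mathcal K$ be the set of sequences of vectors that can be approximated by $X'\Psi$, with $X'$ a bounded sequence in $\gN'$. We have
\[
\gamma^{(k)}(O)X'\Psi=\sum_jE_{kj}X'\gamma(O_j)\Psi .
\]
The $E_{kj}$ are orthogonal in $j$. So, by \eqref{pl}, $\beta_s^{(k)}(O)$ and $\alpha_s^{(k)}(O)$ agree asymptotically on $\mathcal K$.

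They also preserve $\mathcal K$. Indeed, the vector above is approximated by $X''\Psi$, where $X''=\sum_jE_{kj}X'O_j'\in\gN'$ satisfies $X''^*X''\le CZ'$. Then $X''\mathbf 1(Z'\le A)$ is bounded by $C\sqrt A$, and $\|X''\mathbf 1(Z'>A)\Psi\|^2\le C/A$. Induction on the number of factors completes the proof.
\end{proof}

\subsection{Identification of the pressure}

Let $\vartheta$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,\rho_1]$ and to $0$ beyond $2\rho_1$. Let $\st$ be an odd smooth function with $0\le\st'\le1$ and $|\st''|\le C/M$. We require $\st'=1$ on $[-2M,2M]$ and $\st'=0$ outside $[-4M,4M]$.

\begin{proposition}\label{vir}
Let $e$ be a unit vector and $\sa$ a bounded continuous function. At good times,
\[
\sum_a\sa(\eps a)\,\EE\Big[\vartheta(\rho_a)\Big(\sum_{i\ne j\in I_a}\big(e\cdot q_i+\st(e\cdot Y_i)\big)\,e\cdot F_{ij}+n_a-\ell^d\cP(\rho_a)\Big)\Big]\le o(N).
\]
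\end{proposition}
\begin{proof}
{\em Step 1: the auxiliary system.} We use coordinates centered at $a$. Let $V^-$ and $V^+$ be smooth confining potentials that vanish on the cubes of sides $\ell-4\sqrt\ell$ and $\ell+\sqrt\ell$, respectively. Each equals $\ell^{d+1}+|x|^2/2\ell^2$ at distance at least $1$ from its cube, and lies between $0$ and this function.

For $n\le2\rho_1\ell^d$, introduce $n$ auxiliary particles with their strings, denoted by tildes. Let $\varrho$ be their Gibbs state for the pair energy $W_0$ and the potential $V^-$, with partition function $Z_n^-$. It is a bounded perturbation of $\omega_{1/\ell,a}^{\otimes n}$. Let $\tilde L$ be its Liouvillean.

Let $W_\delta$ be the pair energy evaluated at the points $q_i+\delta(e\cdot q_i+\st(e\cdot Y_i))e$. Let $Z_n^\delta$ be the partition function for $W_\delta$ and $V^+$. With $\delta'=\delta\,\sa(\eps a)\vartheta(n/\ell^d)$, define the bounded auxiliary observable
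\[
\mathcal F=W_{\delta'}-W_0+\sum_k(V^+-V^-)(\tilde q_k)+\log(Z_n^{\delta'}/Z_n^-).
\]
Then $\varrho^{\mathcal F}(1)=1$.

Let $\chi^-$ equal $1$ on the cube of side $\ell-3\sqrt\ell$, be supported in that of side $\ell-2\sqrt\ell$, and satisfy $|\nabla\chi^-|^2\le C/\ell$. Comparing the partition functions for $V^-$ and $V^-/2$ by Jensen's inequality gives $\varrho(\sum V^-)\le C\ell^d$. Hence $\varrho(\prod_k\chi^-(\tilde q_k)^2)\ge1-C/\ell$. Finally, let $\chi^+\in C_c^\infty$, $0\le\chi^+\le1$, equal $1$ near $\supp\chi$.

For $|I|=n$, pair the $k$-th element of $I$ with the $k$-th auxiliary particle. Let $S_I$ be the product, over these pairs, of the approximate flip $S=S^{(p)}$ of Lemma \ref{flip}. Put
\[
\Xi_I=\zeta\prod_{i\in I}\chi(q_i)\prod_{j\notin I}\eta(q_j)\prod_k\chi^-(\tilde q_k),\qquad
\Xi'_I=\prod_{i\in I}\chi(q_i)\prod_k\chi^+(\tilde q_k),
\]
and $A_I=\Xi_I'S_I\Xi_I$. Let $\hat\Psi$ be the standard vector of $\vp\otimes\varrho$. Below, norms and scalar products include $\fint$ and the sum over all $I$ with $|I|\le2\rho_1\ell^d$.

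Until the end of Step 3, the parameters $\ell,\delta,M,M',R_1,R_0$ are fixed. The symbol $\approx$ allows errors that vanish when $N\to\infty$ and then $p\to\infty$.

\step{Step 2: an energy--entropy inequality.} By Kaplansky's theorem, $S$ is a strong limit of contractions that are finite sums of elementary Weyl operators tensored with auxiliary operators. By \eqref{norm}, replacing $S$ by such a contraction changes $A\hat\Psi$ and $\alpha_s(A)\hat\Psi$ arbitrarily little, uniformly in $N$. We make this replacement in the present step, so that Lemma \ref{clos} applies.

Let $\mu$ be the spectral measure of $\sK+\tilde L+\mathcal F$ in $A\hat\Psi$. The operator $e^{-(\sK+\tilde L+\mathcal F)}$ is the relative modular operator of $\vp\otimes\varrho^{\mathcal F}$ and $\vp\otimes\varrho$. Since $A_IA_I^*\le\prod_{i\in I}\chi^2(q_i)\prod_{j\notin I}\eta^2(q_j)$, we have
\begin{equation}\label{jar}
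\int e^{-\lambda}d\mu(\lambda)=\fint\sum_I(\vp\otimes\varrho^{\mathcal F})(A_IA_I^*)\le1 .
\end{equation}
By Lemma \ref{clos}, its characteristic function satisfies
\begin{equation}\label{char}
\hat\mu(s)\approx\big(A\hat\Psi,\Theta_s\alpha_s(A)\hat\Psi\big),\qquad\Theta_s=e^{is(\tilde L+\mathcal F)}e^{-is\tilde L}.
\end{equation}
Here $\alpha_s$ also acts on the auxiliary system, by its own dynamics. For $0<s\le1$ and all real $\lambda$,
\[
1-\frac{\sin s\lambda}s\le e^{-\lambda}+\frac C{s^2}\int_0^s|e^{ir\lambda}-1|^2dr .
\]
Step 3 shows that $\int|e^{ir\lambda}-1|^2d\mu\le Cr^2$, up to the errors $\approx$. So \eqref{jar} gives, up to the same errors,
\begin{equation}\label{eeb}
s^{-1}\operatorname{Im}\hat\mu(s)\ge-1-Cs .
\end{equation}

\step{Step 3: the work of the exchange.} Let $S_r$ be $S_I$ evolved by the free dynamics with trap frequency $1/\ell$. On $S_r$, the true generator differs from that free generator by $i[\widetilde W,\cdot]$. Here $\widetilde W$ is the potential energy involving the $2n$ exchanged particles, minus their traps. Therefore $\alpha_s(\Xi'S_{-s}\Xi)-A=\int_0^s\alpha_r(D_r)\,dr$, with
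\[
D_r=\dot\Xi'S_{-r}\Xi+i\Xi'[\widetilde W,S_{-r}]\Xi+\Xi'S_{-r}\dot\Xi .
\]
We claim that $\|\alpha_r(D_r)\hat\Psi\|\le C$, uniformly in $N$ and $p$. For the first term, this follows from Lemma \ref{flip}(iii) and \eqref{norm}. The second is bounded because of the cutoffs. For the third, we use Lemma \ref{apri} and the bound that $\zeta$ imposes on the local number of particles.

By Lemma \ref{flip}(i) and \eqref{norm}, we may replace $S_{-r}$ by $S_I$ on the vectors $\Xi\hat\Psi$, at any time. So $\|(\alpha_s(A)-A)\hat\Psi\|\le Cs$ up to the errors $\approx$, which gives the bound used in Step 2. Expanding $\Theta_s$ in \eqref{char}, we obtain
\[
\hat\mu(s)\approx\hat\mu(0)+\int_0^s\fint\sum_I(\vp_r\otimes\varrho)\big(A_I^*(D_r+i\mathcal FA_I)\big)\,dr+O(s^2).
\]
By Lemma \ref{flip}(ii), $S_I$ asymptotically exchanges the variables $(q,Y)$ of $I$ with the auxiliary ones. We denote this exchange by $\pi$. The function $\Xi'\circ\pi$ equals $1$ near $\supp\Xi$, so the first term of $D_r$ does not contribute. Also $\operatorname{Im}(\Xi\dot\Xi)=|\nabla\Xi|^2/2m$. Up to the errors $\approx$, the imaginary part of the integrand is thus the expectation of
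\[
\Xi_I^2\big(\mathcal F\circ\pi+\widetilde W\circ\pi-\widetilde W\big)+|\nabla\Xi_I|^2/2m .
\]
This expectation is Lipschitz in $r$, uniformly in $N$. Letting $s\to0$ in \eqref{eeb}, we find that at time $0$ it is at least $-1-o_N(1)$.

On $\supp\Xi_I$, the auxiliary positions are at distance more than $1$ from the particles outside $I$. The interaction between $I$ and these particles is nonnegative, $V^-(\tilde q_k)\geq0$, and $V^+(q_i)=0$ for $i\in I$. The external potential varies by $o_N(1)$ over the box. Hence
\[
\mathcal F\circ\pi+\widetilde W\circ\pi-\widetilde W\le(W_{\delta'}-W_0)(q_I,Y_I)+\log(Z_n^{\delta'}/Z_n^-)+o_N(1).
\]

\step{Step 4: conclusion.} Let $M'\to\infty$, which removes $\zeta$. The product of the factors $\chi^2$ and $\eta^2$ is the probability that $I_a=I$. Summed over the boxes, the gradient terms, the factors $\chi^-$ and the constant $-1$ contribute $O(N/\ell)$, with a constant depending on $R_0$. With $n=n_a$ and $\delta'$ as above, we get
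\[
\sum_a\EE\Big[\mathbf 1_{\rho_a\le2\rho_1}\Big((W_{\delta'}-W_0)(q_{I_a},Y_{I_a})+\log(Z_n^{\delta'}/Z_n^-)\Big)\Big]\ge-C_{R_0}N/\ell-o_N(1)N .
\]
By Taylor's formula, $W_{\delta'}-W_0$ equals $-\delta'$ times the double sum in the statement. By Lemma \ref{apri}, the total remainder is $O(\delta^2M^2N)$. We insert the bounds of Lemma \ref{thermo} and divide by $\delta>0$.
\end{proof}

\section{Passing to the limit}\label{s6}

We now prove Theorem \ref{main}. With $\tau=\eps^2t$, put $\cE(t)=\cE_\tau(t)$ and
\[
H(t)=\cD(t)-\log Z-\sum_i\av{U(\tau,\eps q_i)}+\eps^{-d}\int P(U(\tau)-V)\,dx .
\]
Apply Proposition \ref{rad} at time $t-T$ and evolve the resulting state by $\alpha_t$. We obtain a state that agrees with $\vp_t$ on $\gN_T$ and has relative entropy at most $\cD(t-T)+\sigma(t-T)+1$. Proposition \ref{stat} and $\int\sigma\le CN$ then give, for $t_1\le\tau_*/\eps^2$,
\begin{equation}\label{EH}
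\eps^2\int_0^{t_1}\cE\,dt\le C\eps^2\int_0^{t_1}H\,dt+o(N).
\end{equation}

\step{Step 1: the entropy balance.} Put $X_i=\nabla U(\tau,\eps q_i)$. By \eqref{mot}, $v=\dot\Gamma^0+2\sC^0-F$. Hence
\begin{align*}
\frac d{dt}\av{U(\tau,\eps q_i)-\eps X_i\cdot\Gamma_i^0}={}&\eps^2\av{\partial_\tau U}+2\eps\av{X_i\cdot\sC_i^0}-\eps\av{X_i\cdot F_i}\\
&-\eps^2\av{v_i\cdot\nabla^2U(\eps q_i)\Gamma_i^0}+O_R(\eps^3).
\end{align*}
All these expressions are at most quadratic in linear observables, so Lemma \ref{apri} justifies the computation. By Lemma \ref{ito}(i),
\[
-2\eps\sum_i\av{X_i\cdot\sC_i^0}\le\sigma(t-2R)+\eps^2\sum_i\av{|X_i|^2}+C\eps^2\big(Ne^{-R}+\sqrt{N\sigma(t-2R)}\big).
\]
Also $\int_0^{t_1}\sigma(t-2R)\,dt\le S(\vp|\omega)-\cD(t_1)$, and $\cH_0(\vp)\le o(N)$. Define the stress
\[
\mathcal S(t)=\sum_{i<j}\av{(q_i-q_j)\cdot\nabla^2U(\eps q_i)F_{ij}}+\sum_i\av{v_i\cdot\nabla^2U(\eps q_i)\Gamma_i^0}.
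\]
We symmetrize the pair forces, use \eqref{eqU}, and note that $\int n\,\partial_\tau U=\int(n\cP'(n)-\cP(n))\Delta U$. This gives
\begin{equation}\label{bal}
\begin{split}
H(t_1)\le{}&\eps^2\int_0^{t_1}\Big(\mathcal S-\sum_i\av{(\cP'(n)\Delta U)(\eps q_i)}+\eps^{-d}\int(n\cP'(n)-\cP(n))\Delta U\Big)dt\\
&+CNe^{-R}+o(N).
\end{split}
\end{equation}

\step{Step 2: the kinetic part of the stress.} Write $\nabla^2U=\sum_e\sa_e\,e\otimes e$, where $e$ runs over a fixed finite set of unit vectors and $\sa_e$ is linear in $\nabla^2U$. Then $\sum_e\sa_e=\Delta U$. We fix $e$, write $\sa=\sa_e$, and replace all vectors by their components along $e$. Put
\[
\bar\rho_a=\ell^{-d}\sum_j\chi_a^2(q_j),\qquad\sg_i=\sum_a\sa(\eps a)\chi_a^2(q_i)\vartheta(\bar\rho_a).
\]
Given the positions and the assignments of two particles, $\vartheta(\rho_a)-\vartheta(\bar\rho_a)$ is $O(\ell^{-d/2})$ in mean, uniformly in the positions. Since $\nabla^2U$ vanishes at infinity, we get $|\sa(\eps q_i)-\sg_i|\le C\mathsf b_i^2+o(1)$. Therefore
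\[
\sum_i\av{v_i\sa(\eps q_i)\Gamma_i^0}\le\sum_i\av{v_i\sg_i\Gamma_i^0}+C\sqrt R\,\cE+o(N).
\]
The times that are not good are negligible in what follows. We have $\Gamma-\Gamma^0=2c(\lambda-\lambda^0)$, and this test function is supported in $x\ge R$. By Lemma \ref{ito}(ii) with $\Phi=v$ and $\Phi^{\rm out}=0$, replacing $\Gamma^0$ by $\Gamma$ in the last sum costs $CNe^{-R}+o(N)$.

Let $\st_1$ be a bounded primitive of $y\,\st'(y)$. The quantity $\sum_i\av{\sg_i(\st(Y_i)\Pi_i-\st_1(Y_i))}$ is $O(N)$ for fixed parameters, so its time derivative has negligible time average. We compute this derivative with \eqref{mot}.

The terms containing $\dot\sg_i$ are $O(N\ell^{-1/2})$, for fixed $M$, $R_1$ and $R_0$. This follows from Cauchy--Schwarz, using $|\nabla\chi|^2\le C/\ell$ and $\sum_j\chi_a^2(q_j)\le2\rho_1\ell^d$ on the support of $\vartheta(\bar\rho_a)$. Reordering factors costs $o(N)$, since $\st''=O(1/M)$. Using $v=\sB+\sC-\dot Y$, we obtain in time average, up to $o(N)$,
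\begin{equation}\label{kin}
\sum_i\av{\sg_iv_i\Gamma_i}=\sum_i\big\langle\sg_i\big[(1-\st')v\Gamma+\st'(\sB+\sC)\Gamma+\st\,(\sB-\sC)+\st\,F\big]_i\big\rangle ,
\end{equation}
where $\st$ and $\st'$ are evaluated at $Y_i$.

In the first term on the right, write $\Gamma=\Gamma^0+2c(\lambda-\lambda^0)$. Since $|\sg_i|(1-\st')\le C\mathsf b_i^2$, the part containing $\Gamma^0$ is at most $C\sqrt R\,\cE+o(N)$. The other part is $o(N)$. Indeed, $1-\st'$ is supported on an event whose probability vanishes as $M\to\infty$, and the square of the out-field is uniformly integrable by \eqref{vac}.

For the same reason, we may remove the truncation in the second and third terms. Their sum becomes $\sum_i\av{\sg_i[\sB\Pi+\sC(\Pi-2Y)]_i}$. We evaluate it by Lemma \ref{ito}(ii) with $r=R_1$. Let $\tilde\lambda$ be $\lambda$ cut off smoothly in $x<1$. Then $\Pi^{\rm out}=c(\tilde\lambda)$ and $Y^{\rm out}=-c(\tilde\lambda)$, and the in-field associated with $\Pi$ is $b(\tilde\lambda)$. By \eqref{cov}, as $R_1\to\infty$,
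\[
\operatorname{Re}\omega(c(\tilde\lambda)c(g))\to\frac12\int\lambda g=\frac14,
\]
and likewise for $b$. These terms therefore give $(\frac14+\frac14+\frac12)\sum_i\av{\sg_i}+o(N)$, that is,
\[
\sum_a\sa(\eps a)\,\EE[\vartheta(\rho_a)n_a]+o(N).
\]

\step{Step 3: the Gronwall inequality.} Consider the last term of \eqref{kin} and the pair term of $\mathcal S$. The external forces are negligible there. After averaging over the translates of the lattice, two interacting particles are assigned to different boxes with probability $O(\ell^{-1/2})$. So only pairs in the same box matter. The part of the pair term with weight $1-\vartheta(\rho_a)$ is at most $C\cE$.

What remains, together with the result of Step 2, is the quantity estimated in Proposition \ref{vir}. Summing over $e$, we get in time average
\[
\mathcal S\le\sum_a\ell^d\Delta U(\eps a)\,\EE[\vartheta(\rho_a)\cP(\rho_a)]+C\sqrt R\,\cE+CNe^{-R}+o(N).
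\]
Up to these errors, the integrand of \eqref{bal} is at most
\[
\sum_a\ell^d\Delta U(\eps a)\,\EE\big[\vartheta(\rho_a)\cP(\rho_a)-\cP(n)-\cP'(n)(\rho_a-n)\big],\qquad n=n(\tau,\eps a).
\]
The function $\cP$ is bounded on $[0,2\rho_1]$, and it is $C^2$ from $0$ up to a density strictly above $\sup n$. So the bracket is bounded by $C|\rho_a-n|^2$ if $\rho_a\le\rho_1$, and by $C\rho_a$ otherwise. The sum is therefore at most $C\cE$. With \eqref{EH}, we arrive at
\[
H(t_1)\le C\sqrt R\,\eps^2\int_0^{t_1}H\,dt+CNe^{-R}+o(N).
\]
Gronwall's lemma gives $\limsup_N\sup_tH(t)/N\le Ce^{-R+C\sqrt R\,\tau_*}$. Since $R$ is arbitrary,
\begin{equation}\label{fin}
\limsup_{N\to\infty}\ \sup_{0\le t\le\tau_*/\eps^2}H(t)/N\le0 .
\end{equation}

\step{Step 4: conclusion.} Fix $\tau>0$ and put $t=\tau/\eps^2$. Choose $t'\in[t-\eps^{-1/2},t-T]$ at which Proposition \ref{rad} applies and $\sigma(t')\le C\sqrt\eps N$. Between $t'$ and $t$, the quantity $\sum_i\av{U(\tau,\eps q_i)}$ changes by $O(\sqrt\eps N)$.

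The state given by Proposition \ref{rad} at $t'$, evolved to time $t$, therefore satisfies $\cH_\tau\le o(N)$, by \eqref{fin}. Proposition \ref{stat} gives $\cE_\tau(t)\le o(N)$. This proves \eqref{conv} for compactly supported $J$. The general case follows from $\|\eps q_1\|_t\le C$.

Next choose $t'\in[t,t+\eps^{-1/2}]$ in the same way, and observe the system at time $t'+T$. Since $\cD(t)\geq\cD(t')$, Proposition \ref{stat} gives $H(t)\ge-o(N)$. Hence $H(t)=o(N)$. Together with \eqref{conv} and $Un-P(U-V)=f(n)+Vn$, this gives \eqref{free}. Theorem \ref{main} is proved. \qed

\appendix
\section{}

\begin{lemma}\label{thermo}
Let $Z_n^-$ and $Z_n^\delta$ be as in Proposition \ref{vir}. Uniformly for $\rho=n/\ell^d\le2\rho_1$ and $|\delta|\le1/2$,
\begin{align*}
\liminf_{\ell\to\infty}\big(\ell^{-d}\log Z_n^-+f(\rho)\big)&\ge0,\\
\limsup_{\ell\to\infty}\big(\ell^{-d}\log Z_n^\delta+f(\rho)-\delta\cP(\rho)+\rho\log(1+\delta)-|\delta|\,r_{M,R_1}\big)&\le0,
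\end{align*}
where $r_{M,R_1}\to0$ when $M\to\infty$ and then $R_1\to\infty$.
\end{lemma}
\begin{proof}
The first bound follows from (F2), by restricting the loops to the cube where $V^-=0$.

For the second, take $\mu\in\partial f(\rho)$ such that $P(\mu)=\cP(\rho)$, and consider the grand-canonical loop gas with activity $(1+\delta)e^\mu$. Since $w\ge0$, its correlation functions are bounded by products of the intensity. For the same reason, the logarithm of its partition function is $1$-Lipschitz in the intensity measure, for the total variation norm.

Write $Q(s)=x+\xi(s)+Y(s)$. The loop at which $W_\delta$ evaluates the pair energy is $x'+\xi(s)+\delta r(s)e$, where
\[
x'=x+\delta(e\cdot Q(0))e,\qquad r(s)=e\cdot(Q(s)-Q(0))+\st(e\cdot Y(s))-e\cdot Y(s).
\]
The Fourier mode $k\neq0$ of each component of $Q$ has variance at most $\|g\|_{L^2}^2/k^2$. Hence $\EE|r(s)|\le CR_1^{-1/2}+\EE|\st(e\cdot Y)-e\cdot Y|$. We remove $r$ by linear interpolation. By the bound on the two-point function, this changes the logarithm of the partition function by at most $C|\delta|\ell^d\sup_s\EE|r(s)|$.

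For fixed $(\xi,Y)$, the map $x\mapsto x'$ is affine with determinant $1+\delta$. In the variable $x'$, we thus recover the original loop gas, with activity $e^\mu$. Its intensity differs by $o(\ell^d)$ in total variation from that of the loops contained in a parallelepiped of volume $(1+\delta)\ell^d$. Therefore
\[
\log Z_n^\delta+n\big(\mu+\log(1+\delta)\big)\le(1+\delta)\ell^dP(\mu)+|\delta|\ell^dr_{M,R_1}+o(\ell^d).
\]
It remains to use $P(\mu)-\mu\rho=-f(\rho)$.
\end{proof}

\begin{lemma}\label{flip}
Consider two copies of $\gA$ in the state $\omega_{1/\ell,0}^{\otimes2}$, with the corresponding free dynamics. There are unitaries $S^{(p)}\in\gA\otimes\gA$ whose evolutions $S_r^{(p)}$ have the following properties as $p\to\infty$, uniformly for $|r|\le1$.
\begin{enumerate}
\item[(i)] $S_r^{(p)}-S^{(p)}\to0$ strongly.
\item[(ii)] Conjugation by $S^{(p)}$ converges strongly on Weyl operators to the exchange of the two copies.
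\item[(iii)] Conjugation by $S_r^{(p)}$ maps a linear observable to a linear observable, and multiplies its variance by at most a constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h>0$ be the one-particle Hamiltonian in the Araki--Woods representation, and put $\mathsf n=(e^h-1)^{-1}$. Let $(z_j)$ be a dense sequence of test vectors. Cut $[1/p,p]$ into intervals $\mathcal I$ of a very small length $\delta_p$. Let $E$ be the projection onto the finite-dimensional span of the vectors $\mathbf 1_{\mathcal I}(h)z_j$, $j\le p$.

As in the Weyl--von Neumann theorem, the Hilbert--Schmidt norms of $[E,h]$ and $[E,\mathsf n]$ are at most $C_p\delta_p^{1/2}$. If $\delta_p$ is small enough, $E$ is uniformly bounded for the variance norm, and it converges strongly to $1$ in that norm as $p\to\infty$.

Let $S^{(p)}=\exp(i\pi\,d\Gamma(E))$, where the second quantization refers to the normalized difference of the two fields. This unitary exchanges the modes in the range of $E$ and fixes the others. This gives (ii) and (iii).

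Its time derivative is $-2iS^{(p)}d\Gamma(h')$, with $h'=Eh(1-E)+(1-E)hE$. By Wick's formula, $d\Gamma(h')$ has mean $\operatorname{Tr}(h'\mathsf n)$ and variance $\operatorname{Tr}(h'\mathsf nh'(1+\mathsf n))$. Both are at most $C_p\delta_p$. Choosing $\delta_p$ small enough gives (i) on the standard vector, and hence strongly.
\end{proof}

\end{document}
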